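\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\tu}{\mathbin{\triangle}}
\newcommand{\sect}[1]{\langle\!\langle #1\rangle\!\rangle}

\title{On Property FW for Amenable Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct groups of intermediate growth with Property FW, the fixed point property on arbitrary CAT(0) cube complexes. One example is a torsion group generated by a five-state automaton; another one is simple. We also show that every countable amenable group embeds in an amenable group with Property FW. Finally, we establish Property FW for a recently constructed infinite finitely presented simple amenable group.
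\end{abstract}

\maketitle

\section{Introduction}

A group $G$ has {\it Property FW} if each of its cellular actions on a CAT(0) cube complex, possibly of infinite dimension, has a fixed point. This strengthening of Serre's Property (FA) can be expressed without cube complexes. A subset $M$ of a $G$-set is {\it commensurated} if $M\tu gM$ is finite for all $g\in G$, and {\it transfixed} if it differs from a $G$-invariant subset by a finite set. For a finitely generated group $G$, the following are equivalent (see \cite[Section~1]{C1}):
\begin{itemize}
\item $G$ has Property FW;
\item in every $G$-set, every commensurated subset is transfixed;
\item every connected Schreier graph of $G$ has at most one end.
\end{itemize}
Infinite groups known to have Property FW include
\begin{enumerate}
\item those with Kazhdan's Property (T) \cite{NR};
\item some irreducible lattices without Property (T), such as $\mathrm{SL}_2(\Z[\sqrt2])$ \cite{C2};
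\item the Sierpi\'nski carpet group \cite{MNZ}.
\end{enumerate}
The last example, obtained in 2026 by Matte Bon, Nekrashevych and Zheng, is amenable, and answers a question of Cornulier \cite[Question~1.19(2)]{C2}. It is a residually finite group whose amenability is proved by means of random walks. To our knowledge, each part of the following question has remained open.

\begin{question}\label{q}
Can an infinite amenable group with Property FW have subexponential growth? Can it be simple? Can it be finitely presented?
\end{question}

We answer all three parts positively. The first one is our main concern. Grigorchuk's groups \cite{Gri} and Nekrashevych's simple groups of intermediate growth \cite{N} have Schreier graphs which are lines, so they fail to have Property FW. The difficulty is infinite-dimensional, since finitely generated torsion groups have fixed points on all finite-dimensional CAT(0) cube complexes (see \cite{LV}).

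Our first examples are explicit. An element $g$ of a wreath product $L\wr_\Omega\Sym(\Omega)$ consists of a permutation of $\Omega$ and a family $\sect{g_\omega}_{\omega\in\Omega}$ of elements of $L$, its {\it sections}, with the rule $(gh)_\omega=g_{h\omega}h_\omega$. Let $V=\{1,b,c,d\}$ be the Klein four-group and let $F=\langle a\mid a^2\rangle\ast V$. We use two homomorphisms $F\to F\wr_\Omega\Sym(\Omega)$. The first, $\psi$, is Grigorchuk's: $\Omega=\{0,1\}$ and
$$a\mapsto(0\,1),\qquad b\mapsto\sect{a,c},\qquad c\mapsto\sect{a,d},\qquad d\mapsto\sect{1,b}.$$
For the second, $\mu$, we take $\Omega=\{1,\dots,8\}$ and
\begin{align*}
a&\mapsto(1\,5)(2\,6)(3\,7)(4\,8),\\
b&\mapsto(1\,2)(3\,4)\,\sect{1,1,1,1,b,1,a,b},\\
c&\mapsto(1\,3)(2\,4)\,\sect{1,1,1,1,c,a,a,c},\\
d&\mapsto(1\,4)(2\,3)\,\sect{1,1,1,1,d,a,1,d}.
\end{align*}
Let $\xi=(\xi_1,\xi_2,\dots)$ be a sequence in $\{\psi,\mu\}$, with alphabets $\Omega_1,\Omega_2,\dots$. Applying $\xi_1$, then $\xi_2$ to the sections, and so on, we make $F$ act on the rooted tree with levels $\Omega_1\times\dots\times\Omega_m$. Let $G_\xi$ be the resulting group of automorphisms, and $D_m$ the size of the $m$th level. Let $\eta=0.8105\ldots$ be the real root of $x^3+x^2+x-2$, and set
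$$\lambda(\psi)=\eta,\qquad\lambda(\mu)=2,\qquad\lambda_m=\lambda(\xi_1)\cdots\lambda(\xi_m).$$

\begin{theorem}\label{explicit}
Assume that $\lambda_m\to0$. Then $G_\xi$ is an infinite $2$-group of intermediate growth, and its growth function satisfies $\log\gamma(r)\le C(\lambda_mr+D_m)$ for all $r,m$, where $C$ is an absolute constant. If moreover $\mu$ occurs infinitely often in $\xi$, then $G_\xi$ has Property FW.
\end{theorem}

\begin{example}
Since $2\eta^4<1$, the theorem applies to the sequence with period $(\psi,\psi,\psi,\psi,\mu)$. This gives a group with Property FW generated by an automaton with states $1,a,b,c,d$ on $128$ letters. Choosing $m$ with $D_m/\lambda_m$ comparable to $r$, we get $\log\gamma(r)=O(r^{0.971})$.

If instead $\mu$ occurs along an infinite set of density zero, the same choice gives $\log\gamma(r)\le r^{\alpha+o(1)}$, where $\alpha=\log2/\log(2/\eta)=0.7674\ldots$ is the growth exponent of the first Grigorchuk group \cite{B,EZ}.
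\end{example}

The next two theorems are obtained by a limiting process.

\begin{theorem}\label{simple}
There exists an infinite finitely generated simple torsion group of intermediate growth with Property FW.
\end{theorem}

\begin{theorem}\label{embed}
Let $C$ be a countable group.
\begin{itemize}
\item If $C$ is amenable, it embeds in a finitely generated amenable group with Property FW.
\item If all finitely generated subgroups of $C$ have subexponential growth, it embeds in a finitely generated group of intermediate growth with Property FW.
\end{itemize}
\end{theorem}

For the last part of Question \ref{q}, we turn to the groups $\mathsf A_m$ of polygon exchanges introduced in the preprint \cite{OAI}. It is shown there that they are infinite, simple and amenable, and that $\mathsf A_m$ is finitely presented for a suitable large $m$.

\begin{theorem}\label{fp}
Let $m\ge6$ be such that $\mathsf A_m$ is finitely generated. Then $\mathsf A_m$ has Property FW. Hence, by \cite{OAI}, there exists an infinite finitely presented simple amenable group with Property FW.
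\end{theorem}

All the proofs start from the idea by which Cornulier and Kar \cite[Section~2]{CK} obtained Property (FA) for wreath products: commuting conjugates of a subgroup cannot all act essentially on a tree, unless they translate along a common line and so map onto $\Z$. In a cube complex they can all act essentially, but they must use disjoint sets of hyperplanes. We exploit this by counting. If boundedly many elements act on $k$ commuting conjugates at once, they must cross at least $k$ hyperplanes, and we arrange that $k$ is much larger than their length.

\begin{remark}
Lemma \ref{comm} is a variant of a theorem on direct products in \cite[Section~3]{MNZ}, which is applied there to branch groups; the first half of the proof of Proposition \ref{double} is in the same spirit. Our growth estimates use Bartholdi's weights \cite{B} and the inverted orbits of Bartholdi and Erschler \cite{BE1}. Limits of wreath products were used to control growth in \cite{BE2}, and finite alternating groups were used to enforce simplicity by Kionke and Schesler \cite{KS}. Only Theorem \ref{fp} depends on \cite{OAI}.
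\end{remark}

\section{Commuting subgroups}

Throughout this section, $G$ acts on a set $X$ and commensurates $M\subset X$. The function $\ell(g)=|M\tu gM|$ is symmetric and subadditive. By \cite{BPP}, a subgroup transfixes $M$ if and only if $\ell$ is bounded on it. So this property passes to conjugates, to overgroups of finite index, and to subgroups contained in a product of finitely many transfixing subgroups.

For a finitely generated subgroup $K$, let $X(K)$ be the union of the $K$-orbits $O$ such that $O\cap M$ and $O- M$ are both infinite. Only finitely many $K$-orbits meet both $M$ and its complement. Hence $X(K)$ is a finite union of orbits, and is empty if and only if $K$ transfixes $M$. Note that $gX(K)=X(gKg^{-1})$. Recall that a group is {\it virtually indicable} if some subgroup of finite index maps onto $\Z$.

\begin{lemma}\label{comm}
Let $K,N$ be commuting subgroups of $G$, with $K$ finitely generated and $N$ not virtually indicable. Then $N$ acts on $X(K)$ through a finite group.
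\end{lemma}
\begin{proof}
Passing to a subgroup of finite index, we may assume that $N$ preserves each $K$-orbit in $X(K)$, and then that $X$ is one such orbit. So $N$ acts by automorphisms on the connected, locally finite Schreier graph of $K$, and an element fixing a vertex acts trivially. Let $C$ be a finite connected set containing the endpoints of all edges between $M$ and $M^c$. Then $M\cup C$ and $M^c\cup C$ are connected.

Suppose that the image of $N$ is infinite. As it acts freely, there is $g\in N$ with $gC\cap C=\emptyset$. The connected set $gC$ lies in $M$ or in $M^c$; by symmetry, say in $M$. Then $M^c\cup C$ is connected and misses $gC$, so it lies in $gM$ or in $gM^c$. Since $M^c$ is infinite and $M\tu gM$ is finite, it lies in $gM^c$. Thus $gM\subset M- C\subsetneq M$, and the homomorphism $h\mapsto|M- hM|-|hM- M|$ from $N$ to $\Z$ is nonzero, a contradiction.
\end{proof}

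\begin{proposition}\label{mult}
Let $L$ be a group with finite generating set $S$, not virtually indicable. Let $e_1,\dots,e_r:L\to G$ be homomorphisms with pairwise commuting images, and set $\Delta(g)=e_1(g)\cdots e_r(g)$. If $k$ of the groups $e_i(L)$ do not transfix $M$, then
$$\sum_{s\in S}\ell(\Delta(s))\ge k.$$
\end{proposition}
\begin{proof}
The set $X_i=X(e_i(L))$ is invariant under every $e_j(L)$. By Lemma \ref{comm}, the group $N_i=\prod_{j\ne i}e_j(L)$ acts on it through a finite group. Since $e_j(L)$ has only infinite orbits in $X_j$, the $X_i$ are pairwise disjoint. If $M\cap X_i$ is $\Delta(L)$-invariant, then it has finitely many translates under $e_i(L)\subset N_i\Delta(L)$, which forces $X_i=\emptyset$. So each nonempty $X_i$ meets $M\tu\Delta(s)M$ for some $s\in S$.
\end{proof}

We also need a form of the Helly property of median graphs.

\begin{lemma}\label{helly}
Let $K_1,\dots,K_r$ be subgroups of $G$ without proper subgroups of finite index. If each $\langle K_i,K_j\rangle$ transfixes $M$, so does $\langle K_1,\dots,K_r\rangle$.
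\end{lemma}
\begin{proof}
Let $r\ge3$. By induction, for $i=1,2,3$ there is a set $P_i$, with $P_i\tu M$ finite, invariant under all $K_j$ with $j\ne i$. Let $P$ be the set of points lying in at least two of the $P_i$; then $P\tu M$ is finite. A given $K_j$ preserves two of the three sets, say $P_1$ and $P_2$, and so fixes the finite set $P_1\tu P_2$ pointwise. Since $P_1\cap P_2\subset P\subset P_1\cup P_2$, it preserves $P$.
\end{proof}

\section{Groups of intermediate growth}

This section contains the proof of Theorem \ref{explicit}. Let $\rho\in\{\psi,\mu\}$, with alphabet $\Omega$. For a quotient $L$ of $F$, write $\rho[L]$ for the image of $F$ in $L\wr_\Omega\Sym(\Omega)$. Thus $G_\xi=\xi_1[G_{\xi'}]$, where $\xi'=(\xi_2,\xi_3,\dots)$. The image of $F$ in $\Sym(\Omega)$ is a $2$-group, namely $\Z/2\Z$ or $V\wr\Z/2\Z$.

\begin{lemma}\label{index}
\textup{(1)} For all $\omega,\omega'\in\Omega$ and $h\in F$, there is $g\in F$ with $g\omega=\omega'$ and $g_\omega=h$. The same holds on every level of the tree.

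\textup{(2)} If $L$ is torsion, then $\rho[L]$ contains $K^\Omega$ for some normal subgroup $K$ of finite index in $L$.
\end{lemma}
\begin{proof}
(1) Any point can be moved to any other with trivial section, using $a$ and, for $\mu$, the action of $V$ on $\{1,2,3,4\}$. Moreover each of $a,b,c,d$ is a section of a generator. Composing gives the first claim, and the second follows by induction.

(2) Let $K$ be the intersection of $\rho[L]$ with the copy of $L$ at $\omega$. By (1), it is normal in $L$ and independent of $\omega$. For $\rho=\psi$ we have $b\in K$, so $L/K$ is a torsion group generated by two involutions, hence finite. For $\rho=\mu$ we compute
\begin{align*}
(daba)^2&\mapsto\sect{1,a,a,1,da,ad,d,d},\\
(daca)^2&\mapsto\sect{1,1,1,1,d,ad,d,da}.
\end{align*}
So $(daba)^4$ and $(daca)^4$ are supported on $\{5,6\}$ and $\{6,8\}$ respectively, and both have section $(ad)^2$ at $6$. The stabiliser of $6$ fixes $5,7,8$, so conjugating by it preserves these supports. Taking commutators and using (1), we find that $K\supset[R,R]$, where $R$ is the normal closure of $(ad)^2$ in $L$. In $L/R$ the element $d$ is central, with dihedral quotient, so $L/R$ is finite. Then $R$ is finitely generated and torsion, so $R/[R,R]$ is finite as well.
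\end{proof}

Following \cite{B}, give the letters the weights
$$\|1\|=0,\quad\|a\|=1-\eta^3,\quad\|b\|=\eta^3,\quad\|c\|=1-\eta^2,\quad\|d\|=1-\eta.$$
Since $\|b\|=\|c\|+\|d\|$, the triangle inequality holds on $V$. The weight of a word is the sum of the weights of its letters. For $g\in F$, let $\|g\|$ be the weight of the reduced word; this is a subadditive function.

Call a word $v_0av_1\cdots av_p$ {\it alternating} if all $v_i$ lie in $V$; we allow $v_i=1$. Any word is made alternating by multiplying together consecutive letters of $V$ and inserting the letter $1$ where needed. This does not increase the weight. We never cancel a subword $a1a$. For an alternating word $w$, define $w_\omega$ by taking sections letter by letter and making the result alternating. Iterating defines $w_u$ for each vertex $u$ of the tree.

\begin{lemma}\label{contract}
For every alternating word $w$ and every $m$, we have
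$$\sum_{|u|=m}\|w_u\|\le\lambda_m\|w\|+D_m.$$
In particular, the same inequality holds for elements of $F$.
\end{lemma}
\begin{proof}
For $v\in V$ we have $\sum_\omega\|v_\omega\|\le\lambda(\rho)(\|a\|+\|v\|)$. This is clear for $\mu$. For $\psi$ and $v=b,c,d$, both sides equal $\eta,\eta^2,\eta^3$ respectively. As $a$ has trivial sections, we get $\sum_\omega\|w_\omega\|\le\lambda(\rho)(\|w\|+1)$. Since $2\lambda(\rho)\le|\Omega|$, the lemma follows by induction on $m$.
\end{proof}

For a quotient $L$ of $F$, let $\kappa(L)$ be the least finite value of $|P\tu Q|$, where $P,Q$ are subsets of an $L$-set, $P$ is $a$-invariant, $Q$ is $V$-invariant, and $P$ is not transfixed. If there is no such value, set $\kappa(L)=\infty$. Clearly $\kappa(L)\ge1$. If $M$ is commensurated and not transfixed, we can take $P=M\cap aM$ and $Q=\bigcap_{v\in V}vM$. So $\kappa(L)=\infty$ implies Property FW. The homomorphism $\mu$ was designed for the following inequality.

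\begin{proposition}\label{double}
If $L$ is a torsion quotient of $F$, then $\kappa(\psi[L])\ge\kappa(L)$ and $\kappa(\mu[L])\ge2\kappa(L)$.
\end{proposition}
\begin{proof}
Let $G=\rho[L]$, a torsion group, and let $P,Q\subset X$ be as in the definition of $\kappa(G)$. Then $M=P$ is commensurated. Take $K$ as in Lemma \ref{index}, let $K_\omega$ be its copy at $\omega$, and set $X_\omega=X(K_\omega)$, so that $gX_\omega=X_{g\omega}$. As $K^\Omega$ has finite index in $G$, it does not transfix $M$. Hence the $X_\omega$ are nonempty.

Let $N_\omega$ be the group of elements of $G$ fixing $\omega$ with trivial section. It commutes with $K_\omega$, so by Lemma \ref{comm} it acts on $X_\omega$ through a finite group. As it contains $K_{\omega'}$ for $\omega'\neq\omega$, the $X_\omega$ are pairwise disjoint. By Lemma \ref{index}(1), each $N_\omega\backslash X_\omega$ is an $L$-set, and the elements moving $\omega$ to $\omega'$ with trivial section identify all of these with a single $L$-set $\bar X$. Under these identifications, $g\in G$ induces the map $g_\omega$ from $N_\omega\backslash X_\omega$ to $N_{g\omega}\backslash X_{g\omega}$.

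For $R\subset X$, let $R_\omega\subset\bar X$ be the image of $R\cap X_\omega$. Then
$$(gR)_{g\omega}=g_\omega R_\omega\qquad\text{and}\qquad\sum_\omega|R_\omega\tu R'_\omega|\le|R\tu R'|.$$
The preimage of $Q_\omega$ in $X_\omega$ is a finite union of translates of $Q\cap X_\omega$, so it differs from $M\cap X_\omega$ by a finite set and is not transfixed by $K_\omega$. As $X_\omega\to\bar X$ has finite fibres, $Q_\omega$ is not transfixed by $L$. We now read off the invariance of $P$ and $Q$.
\begin{itemize}
\item For $\rho=\psi$, we have $P_0=P_1$, while $Q_0$ is $a$-invariant and $Q_1$ is $V$-invariant. So $|P\tu Q|\ge|Q_0\tu Q_1|\ge\kappa(L)$.
\item For $\rho=\mu$, we have $P_i=P_{i+4}$ and $Q_i=Q_1$ for $1\le i\le4$. The sets $Q_6,Q_7$ are $a$-invariant, and $Q_5,Q_8$ are $V$-invariant. So
\[|P\tu Q|\ge\sum_{i=1}^4|Q_1\tu Q_{i+4}|\ge|Q_5\tu Q_6|+|Q_7\tu Q_8|\ge2\kappa(L).\qedhere\]
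\end{itemize}
\end{proof}

\begin{proof}[Proof of Theorem \ref{explicit}]
By Lemma \ref{index}(1), $G_\xi$ is transitive on each level, hence infinite. An element of length at most $r$ is determined by its action on the $m$th level, for which there are at most $(8!)^{D_0+\dots+D_{m-1}}\le(8!)^{D_m}$ choices, and by its $D_m$ sections. By Lemma \ref{contract} these can be listed, with separators, in a word of length $O(\lambda_mr+D_m)$. This gives the bound on $\gamma$, and hence subexponential growth.

Let $g\in F$ and choose $m$ with $\lambda_m\|g\|<\|a\|$. Let $u$ be a vertex of level $m$, let $q$ be the length of its $g$-orbit, which is a power of $2$, and set $h=(g^q)_u$. The section of $g^{qn}$ at $g^iu$ is the conjugate of $h^n$ by $(g^i)_u$. So Lemma \ref{contract} gives $q\|h^n\|\le\lambda_mqn\|g\|+O(1)$ as $n\to\infty$. An element $h$ of the free product $F$ satisfies either $h^2=1$ or $\|h^n\|\ge n\|a\|-O(1)$; here it must be the former. As this holds for all $u$, the order of $g$ in $G_\xi$ is a power of $2$. An infinite finitely generated torsion group does not have polynomial growth \cite{Gro}, so the growth is intermediate.

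The hypothesis $\lambda_m\to0$ holds for every shift of $\xi$, so all the corresponding groups are torsion. By Proposition \ref{double}, $\kappa(G_\xi)\ge2^j$ whenever $\mu$ occurs at least $j$ times in $\xi$. If it occurs infinitely often, then $\kappa(G_\xi)=\infty$.
\end{proof}

\section{Simple groups and embeddings}

We now prove Theorems \ref{simple} and \ref{embed}. We define a family of groups $W_n$, show that each is a limit of others in which its generators act with high multiplicity, and conclude by Baire's theorem.

Write $[n]=\{1,\dots,n\}$; the groups $\Sym(I)$ and $\Alt(I)$ consist of finitely supported permutations. For a group $H$ and $|I|\ge5$, let $E(H,I)\le H\wr_I\Sym(I)$ consist of the elements whose permutation is even and whose sections have product in $[H,H]$. It is generated by $\Alt(I)$ and the elements $\sect{h,h^{-1},1,\dots}$, with $h$ in a generating set of $H$. Indeed, the commutators of $\sect{h,h^{-1},1,\dots}$ and $\sect{h',1,h'^{-1},\dots}$ and their conjugates give $[H,H]^{(I)}$, modulo which the claim is clear. Consequently $E(H,I)$ is generated by the $H^{(I)}$-conjugates of $3$-cycles, which we call {\it twisted $3$-cycles}. It is perfect, and is the derived subgroup of $H\wr_I\Sym(I)$.

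\begin{lemma}\label{E}
\textup{(1)} If $I$ is covered by subsets $I_j$ of size at least $5$ whose intersection graph is connected, then the $E(H,I_j)$ generate $E(H,I)$. This applies to the translates of a subset $I_0$ under a transitive group generated by elements $g$ with $gI_0\cap I_0\ne\emptyset$.

\textup{(2)} If $|I|\ge10$, every element with nontrivial permutation normally generates $E(H,I)$. In particular, for infinite $I$ this group has no proper subgroup of finite index.
\end{lemma}
\begin{proof}
(1) The $\Alt(I_j)$ generate $\Alt(I)$; now conjugate by $H^{(I)}$.

(2) The normal closure maps onto $\Alt(I)$, so it contains an element moving a $5$-element set $J$ off itself. In the quotient, $E(H,J)$ thus becomes abelian, hence trivial. Its conjugates generate $E(H,I)$.
\end{proof}

Let $\Gamma=G_{(\psi,\psi,\dots)}$ be the first Grigorchuk group, acting on infinite binary sequences. Let $o=000\cdots$ and let $Y$ be the set of eventually zero sequences. The generators, and hence all elements of $\Gamma$, preserve $Y$ and have trivial section at every long enough prefix of a given $y\in Y$. By Lemma \ref{index}(1), $Y$ is an orbit. As $V$-orbits in $Y$ have at most two points, its Schreier graph has linear growth. The next lemma is proved in \cite{BE1} for the point $111\cdots$.

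\begin{lemma}\label{inverted}
For $s_1,\dots,s_r\in\{a,b,c,d\}$, the set $\{s_1\cdots s_to:t\le r\}$ has $O(r^\alpha)$ elements.
\end{lemma}
\begin{proof}
For an alternating word $w$, let $R(w)\subset F$ be the set of products $xy$, where $x$ has length at most $3$ and $y$ is a suffix of $w$. It has $O(\|w\|+1)$ elements. The sections of $x$ have length at most $2$, and $y_\omega$ is a suffix of $w_\omega$ multiplied on the left by an element of $V$. So taking the section at $\omega$ maps $R(w)$ into $R(w_\omega)$.

Let $w$ be the alternating form of $s_r\cdots s_1$. Then $g=s_t\cdots s_1$ lies in $R(w)$, and $g^{-1}o$ is the word $u=g^{-1}0^m$ followed by $(g_u)^{-1}o$. By Lemma \ref{contract}, the number of such points is at most $\sum_{|u|=m}|R(w_u)|=O(\eta^mr+2^m)$. Take $(2/\eta)^m$ comparable to $r$.
\end{proof}

Fix a finitely generated perfect group $H$, possibly trivial. For $n\ge10$, the group $B_n=E(\Gamma,[n])$ acts faithfully on $Z_n=[n]\times Y\times\{0,1\}$, fixing the last coordinate. Set
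$$\Phi_n=E(H,Z_n),\qquad W_n=(\Phi_n\times\Phi_n)\rtimes B_n,$$
and let $A_n=E(H,[n]\times\{o\}\times\{0,1\})\cong H^{2n}\rtimes\Alt(2n)$. By Lemma \ref{E}(1), the $B_n$-conjugates of $A_n$ generate $\Phi_n$. So $W_n$ is a quotient of the finitely generated group $\widetilde W_n=(A_n\times A_n)\ast B_n$. Let $\theta$ be the automorphism of $W_n$ which exchanges the two factors $\Phi_n$ and fixes $B_n$ pointwise.

\begin{lemma}\label{Wn}
If $H$ is amenable, or torsion, or of subexponential growth, then so is $W_n$.
\end{lemma}
\begin{proof}
The first two cases are clear. An element of length $r$ can be written $g_1x_1g_1^{-1}\cdots g_rx_rg_r^{-1}\,g$, where each $x_t$ is trivial or a generator of $A_n\times A_n$, and the $g_t$ are prefixes of a word of length at most $r$ representing $g\in B_n$. Its component in $\Phi_n\times\Phi_n$ is supported on $O\times\{0,1\}$, where $O=\bigcup_tg_t([n]\times\{o\})$. For fixed $i$, the sections of $g_t$ at $g_t^{-1}i$ are prefixes of one word of length $O(r)$ in $\Gamma$. So $O$ has $O(r^\alpha)$ points by Lemma \ref{inverted}, and lies in a fixed set of size $O(r)$. There are thus $\exp O(r^\alpha\log r)$ choices for $O$, the two permutations, and the lengths of the sections in $H$. These lengths have sum $O(r)$. For each $\varepsilon>0$, balls of radius $t$ in $H$ have size at most $C_\varepsilon e^{\varepsilon t}$, so there are $e^{o(r)}$ choices for the sections. There are also $e^{o(r)}$ choices for $g$.
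\end{proof}

Let $k\ge1$, $m\ge2$ and $N=2kn2^m$. Identify $[N]$ with $\Z/2k\Z\times[n]\times\{0,1\}^m$. Since $Y=\{0,1\}^m\times Y$, this identifies $Z_N$ with $\Z/2k\Z\times Z_n$. In $[N]$ and in $Z_N$, we call the subset with first coordinate $j$ the $j$th {\it sheet}. Taking sections at level $m$, and recalling that $B_n$ is perfect, we obtain commuting copies of $W_n$ in $W_N$, one on each sheet. Let
$$\Delta:W_n\to W_N,\qquad\Delta(g)=(g,\theta g,g,\theta g,\dots,g,\theta g).$$

We perturb $\Delta$ so as to connect the sheets. View $\Sigma=[n]\times\{0,1\}^{m-2}\times\{0,1\}$ as a subset of $Z_n$ via $(i,u,e)\mapsto(i,uo,e)$. Define injections $\iota_j:\Sigma\to[N]$, for $j\in\Z/2k\Z$, by
$$\iota_j(i,u,0)=\begin{cases}(0,i,u01)&\text{if }j=0,\\(j,i,u10)&\text{if }j\ne0,\end{cases}\qquad\iota_j(i,u,1)=(j+1,i,u11).$$
Their images are disjoint. Letting $\Alt(\Sigma)$ act on all of them simultaneously gives a homomorphism
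$$\sigma:E(H,\Sigma)\to\Alt(\Sigma)\to\Alt(N)\le B_N.$$
Its image fixes the points $(j,i,u00)$, so it commutes with $\Delta(E(H,\Sigma)^2)$. As $A_n\le E(H,\Sigma)$, we can define a homomorphism $q=q_{k,m}:\widetilde W_n\to W_N$ by
$$q(g)=\Delta(g)\quad(g\in B_n),\qquad q(x,x')=\Delta(x,x')\sigma(x')\quad(x,x'\in A_n).$$
Let $S_0$ be the union of finite generating sets of $B_n$ and $A_n\times\{1\}$.

\begin{proposition}\label{approx}
\textup{(1)} Let $w\in\widetilde W_n$. For all large $m$, we have $q(w)=1$ if and only if $w$ is trivial in $W_n$.

\textup{(2)} The homomorphism $q$ is surjective.

\textup{(3)} If $W_N$ commensurates a set $M$ without transfixing it, then $\sum_{s\in S_0}\ell(q(s))\ge k$.
\end{proposition}
\begin{proof}
(1) Write $w=g\prod_tg_t(x_t,x_t')g_t^{-1}$ with $g,g_t\in B_n$, and let $g\cdot(x,x')$ be its image in $W_n$. For large $m$, each $g_t$ has trivial section at every vertex $(i,0^{m-2})$. Then $g_tA_ng_t^{-1}\le E(H,\Sigma)$, and $\Delta(g_t)\sigma(x_t')\Delta(g_t)^{-1}=\sigma(g_tx_t'g_t^{-1})$. It follows that
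$$q(w)=\Delta(g)\Delta(x,x')\sigma(x').$$
This is trivial if $g,x,x'$ are. Conversely, if it is trivial then $\Delta(x,x')\in\Phi_N^2\cap B_N=\{1\}$, so $x=x'=1$ and $g=1$.

(2) We first show that $\Delta(B_n)$ and $\sigma(A_n)$ generate $B_N$. Let $x,y\in A_n$ be the cycles $(1\,2\,3)$ and $(1\,4\,5)$ of $[n]\times\{o\}\times\{0\}$. Choose $h\in\Gamma$ fixing $0^{m-2}$ with section $aba$, so that $h$ fixes $v=0^{m-2}01$ and moves $0^{m-2}10$. Let $g=\sect{h,1,1,1,1,h^{-1},1,\dots}\in B_n$. The elements $\sigma(x)$ and $\Delta(g)\sigma(y)\Delta(g)^{-1}$ are products of disjoint twisted $3$-cycles, and their supports meet only in $(0,1,v)$. So their commutator is a twisted $3$-cycle on three points of the form $(0,i,v)$. By Lemma \ref{index}(1), its $\Delta(B_n)$-conjugates include all twisted $3$-cycles of the $0$th sheet $I_0$ whose three points have distinct coordinates in $[n]$. These generate $E(\Gamma,I_0)$. The group $\langle\Delta(B_n),\sigma(A_n)\rangle$ is transitive on $[N]$, and no element of $\Delta(B_n)\cup\sigma(A_n)$ moves $I_0$ off itself. By Lemma \ref{E}(1), it is all of $B_N$.

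So the image $R$ of $q$ maps onto $B_N$. It also contains $\Delta(\Phi_n\times\{1\})$. Let $j\in\{0,1\}$, and let $g\in B_N$ act as $(1\,2\,3)\in B_n$ on the $j$th sheet and trivially elsewhere. Pick $\varphi\in\Phi_N^2$ with $\varphi g\in R$. As $\varphi$ has finite support, there is a $3$-cycle $z$ of $\{1\}\times Y\times\{0\}$ such that $\varphi$ commutes with $g\Delta(z,1)g^{-1}$. Then $R$ contains $g\Delta(z,1)g^{-1}\Delta(z,1)^{-1}$. This is a nontrivial permutation of the $j$th sheet, lying in the first factor $\Phi_N$ if $j=0$ and in the second if $j=1$. Conjugating by $\Delta(\Phi_n\times\{1\})$ and using Lemma \ref{E}(2), we see that $R$ contains the subgroup $E(H,\{j\}\times Z_n)$ of that factor.

The group $R$ is transitive on the corresponding copy of $Z_N$. Indeed, $\Delta(B_n)$ has two orbits in each sheet, the elements $q(1,x')$ join each of them to its counterpart in the next sheet, and we have just joined the two orbits in the $j$th sheet. No element of $q(A_n^2)\cup q(B_n)$ moves this sheet off itself. By Lemma \ref{E}(1), $R$ contains the whole factor $\Phi_N$. Hence $R=W_N$.

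(3) The set $S_0$ generates $U=(\Phi_n\times\{1\})\rtimes B_n$ in $W_n$, and $q=\Delta$ on $S_0$. A subgroup of finite index in $U$ contains the perfect group $\Phi_n$, with torsion quotient, so $U$ is not virtually indicable. Let $U_j$ be the copy of $\theta^j(U)$ on the $j$th sheet. The $U_j$ with $j$ of a given parity are conjugate under $\Alt(N)$. By Proposition \ref{mult}, it suffices to show that they cannot all transfix $M$.

Suppose they do. By Lemma \ref{index}(2), the product of the $2k$ copies of $B_n$ has finite index in $B_N$, so $B_N$ transfixes $M$. Each factor $\Phi_N$ is generated by the groups $E(H,I\times Y\times\{0,1\})$ with $I\subset[N]$ and $|I|=3$. Any two of these generate a subgroup conjugate into $U_0$ or $U_1$. By Lemmas \ref{E}(2) and \ref{helly}, both factors transfix $M$. Hence so does $W_N$, a contradiction.
\end{proof}

Let $\Pi$ be a group with finite generating set $S$. Its quotients, identified with their kernels, form a compact metrisable subspace of $2^\Pi$. For a quotient $G$, let $c(G)$ be the least value of $\sum_{s\in S}|M\tu sM|$ over all commensurated, non-transfixed subsets $M$ of $G$-sets. This sum counts the edges of the Schreier graph between $M$ and $M^c$. Property FW means that $c(G)=\infty$.

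\begin{lemma}\label{closed}
For each integer $k$, the condition $c(G)\le k$ is closed.
\end{lemma}
\begin{proof}
Let $G_i\to G$, and let $M_i\subset X_i$ realise $c(G_i)\le k$. Root $X_i$ at an endpoint of an edge leaving $M_i$. After extraction, the rooted Schreier graphs, with their subsets, converge to a transitive $G$-set $X$ with a subset $M$, left by at least one and at most $k$ edges. If $M$ were finite, then for large $i$ a copy of it, with all adjacent edges, would appear in $X_i$. Removing this copy from $M_i$ would contradict minimality. Likewise $M^c$ is infinite. So $M$ is not transfixed.
\end{proof}

\begin{proof}[Proof of Theorems \ref{simple} and \ref{embed}]
For Theorem \ref{simple}, take $H=\{1\}$. For Theorem \ref{embed}, we may assume $C$ infinite. By \cite[Section~3]{BE2}, $C$ lies in the derived subgroup of a countable group $C_1$ which is a directed union of groups virtually embedding in finite powers of $C$. So $C_1$ satisfies the same hypothesis as $C$. It embeds in a finitely generated group $C_2$ which is amenable in the first case \cite{OO}, and of subexponential growth in the second \cite{BE2}. We take $H=E(C_2,[5])$. This finitely generated perfect group contains $C$, and is amenable or of subexponential growth accordingly.

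Let $\Pi$ be the free product of $H$ and a free group of finite rank. Call $p:\Pi\to W_n$ {\it admissible} if it is surjective and embeds $H$ in the subgroup $H^{2n}\times H^{2n}$ of $A_n\times A_n$. We choose the rank large enough for such a map to exist. Let $\mathcal C$ be the closure of the set of admissible quotients, for all $n\ge10$. Every group in $\mathcal C$ is infinite and contains $H$.

Let $p$ be admissible. Lift it to $\tilde p:\Pi\to\widetilde W_n$, with $\tilde p(H)\le A_n\times A_n$, and set $p_{k,m}=q_{k,m}\circ\tilde p$. For each $s$ in a finite generating set of $\widetilde W_n$ containing $S_0$, choose $w_s\in\Pi$ such that $\tilde p(w_s)$ and $s$ have the same image in $W_n$. Fix $k$. By Proposition \ref{approx}(1), $\ker p_{k,m}$ tends to $\ker p$ as $m\to\infty$, and $p_{k,m}(w_s)=q_{k,m}(s)$ for large $m$. By (2) and (3), $p_{k,m}$ is then admissible, and the quotient it defines satisfies $c\ge k/\sum_s|w_s|$. The denominator does not depend on $k$. With Lemma \ref{closed}, this shows that for every $j$ the condition $c>j$ is open and dense in $\mathcal C$. So Property FW holds on a comeagre subset of $\mathcal C$.

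Amenability, subexponential growth and being torsion are countable intersections of open conditions. These are, respectively, the existence of a $(1/j)$-F\o lner set, the existence of $r$ with $\gamma(r)<(1+1/j)^r$, and the finiteness of the order of a given $w\in\Pi$. By Lemma \ref{Wn}, each of the three properties is comeagre in $\mathcal C$ if $H$ has it.

Finally let $H=\{1\}$, so that $\Phi_n=\Alt(Z_n)$ is simple. The normal closure of an element of $W_n$ which acts nontrivially on one of the two copies of $Z_n$ contains the corresponding factor $\Phi_n$. For $w\in\Pi$, consider the open condition that $w$ is trivial or normally generates the group. We claim that it is dense. Let $p$ be admissible with $p(w)\ne1$. Composing $p$ with $\theta$ if necessary, we may assume that the normal closure of $p(w)$ contains $(1,x')$ for some $x'\neq1$ in $A_n$. For large $m$, the normal closure of $p_{1,m}(w)$ then contains $q_{1,m}(1,x')$. This element has nontrivial image in $\Alt(N)$. Its normal closure therefore contains both factors $\Phi_N$, and maps onto $B_N$ by Lemma \ref{E}(2). This proves the claim, so simplicity is comeagre too.

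By Baire's theorem, some group in $\mathcal C$ has Property FW together with all the other relevant properties. Being infinite with Property FW, it is not virtually nilpotent, so it does not have polynomial growth \cite{Gro}.
\end{proof}

\section{A finitely presented example}

We recall the groups of \cite{OAI}. Let $\tau$ be the golden ratio, $\OO=\Z[\tau]$, and $\nu$ a fixed large power of $\tau$. Consider the linear forms
$$f_1=x,\qquad f_2=y,\qquad f_3=y-\nu x,\qquad f_4=x-\nu y.$$
A {\it cell} is a set $\bigcap_if_i^{-1}(I_i)$, where each $I_i\subset f_i([0,1]^2)$ is an interval with endpoints in $\OO$. Take $m$ copies of $[0,1]^2$, called {\it tracks}. A {\it polygon} is a finite union of cells in the tracks; boundaries are ignored throughout. The group $\mathsf F_m$ consists of the bijections which, on each of finitely many cells, act by a translation in $\OO^2$ and possibly a change of track. A {\it $3$-cycle} is an element permuting three disjoint translates of a cell cyclically, by translations, and $\mathsf A_m$ is the subgroup generated by the $3$-cycles. We use two facts from \cite[Section~3]{OAI}:
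\begin{itemize}
\item[(a)] $\mathsf A_m$ is infinite and simple, and equals $[\mathsf F_m,\mathsf F_m]$;
\item[(b)] if $U,U'$ are polygons and the area of $U$ is less than both $m/10$ and the area of $U'$, then some element of $\mathsf A_m$ maps $U$ into $U'$.
\end{itemize}

Let $G=\mathsf A_m$ be finitely generated, with $m\ge6$. The {\it height} of $i+j\tau\in\OO$ is $\max(|i|,|j|)$. Multiplication by a fixed element of $\OO$ increases heights by at most a constant factor, and $\tau^{-j}$ has height $O(\tau^j)$. A nonzero element of height $h$ has absolute value at least $1/(2h)$, since its norm is a nonzero integer.

Translating the tracks modulo $\Z^2$ by vectors of $\OO^2$ with sum zero gives an element of $G$, by (a). These elements form a finitely generated abelian group, so such an element has length $O(n)$ if the coordinates of the vectors have height $O(n)$. For $\pi\in\Alt(5)$ and a polygon $D\subset[0,1]^2$, let $\pi_D\in G$ permute the copies of $D$ in the first five tracks according to $\pi$.

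\begin{lemma}\label{length}
For $1\le i\le4$, let $J_i\subset\R/\Z$ be a finite union of arcs with endpoints in $\{j\tau:|j|\le n\}$. Let $D=\{z\in[0,1]^2:f_i(z)\in J_i\text{ for all }i\}$. Then $\pi_D$ has length $O(n)$, uniformly in the $J_i$.
\end{lemma}
\begin{proof}
Since $\Alt(5)$ is perfect and $[\pi_D,\pi'_{D'}]=[\pi,\pi']_{D\cap D'}$, it suffices to treat $D=f_i^{-1}(J_i)$ for a single $i$. As involutions generate $\Alt(5)$, we may assume $\pi^2=1$, so that $\pi_D\pi_{D'}=\pi_{D\tu D'}$. Let $J$ be an arc from $0$ to $\tau$, and $x=\pi_{f_i^{-1}(J)}$. Comparing endpoints, we see that $J_i$ or its complement is the symmetric difference of some of the arcs $J+j\tau$ with $-n\le j<n$. Let $g$ translate the first five tracks by $\tau$ and the sixth by $-5\tau$, horizontally if $i=1,4$ and vertically if $i=2,3$. On the first five tracks, $g$ adds $\tau$ to $f_i$ modulo $1$. So, up to a factor $\pi_{[0,1]^2}$, we have $\pi_D=\prod_{j=-n}^{n-1}g^jx^{\epsilon_j}g^{-j}$ with $\epsilon_j\in\{0,1\}$. This product telescopes to a word of length $O(n)$.
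\end{proof}

\begin{proof}[Proof of Theorem \ref{fp}]
Suppose that $G$ commensurates a set $M$ without transfixing it. For a polygon $U$, let $G_U$ be generated by the $3$-cycles supported in $U$; subdividing cells shows that $gG_Ug^{-1}=G_{gU}$. Let $\varepsilon$ be a negative power of $\tau$, and let $t\in\OO^2$ satisfy $t+[0,\varepsilon]^2\subset[0,1]^2$. Let $U(t,\varepsilon)$ be the union of the copies of this square in all tracks. As $\varepsilon$ is a unit of $\OO$, the map $z\mapsto t+\varepsilon z$ induces an isomorphism $e_{t,\varepsilon}:G\to G_{U(t,\varepsilon)}$.

We claim that $G_{U(t,\varepsilon)}$ does not transfix $M$. Take a power $\varepsilon'$ of $\tau$ with $2\varepsilon'^2<\min(\varepsilon^2,1/10)$. The group $G$ is generated by finitely many $3$-cycles whose supports have area less than $m\varepsilon'^2$. By (b), it is thus generated by finitely many conjugates of the infinite simple group $G_{U(0,\varepsilon')}$. By (b) again, any two of these generate a subgroup conjugate into $G_{U(t,\varepsilon)}$. So the claim follows from Lemma \ref{helly}.

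Choose a finite generating set $S$ of $G$ consisting of $3$-cycles whose cells lie in three distinct tracks. This is possible: given a $3$-cycle on cells $C_1,C_2,C_3$, take translates $C_4,C_5$ in two unused tracks, and note that the cycles $(C_i\,C_4\,C_5)$ generate $\Alt(5)$.

Let $T$ be the set of the $n^2$ points whose coordinates are fractional parts of numbers $j\tau$ with $0\le j<n$. The elements of $f_i(T)$ are bounded and have height $O(n)$. So there is $\delta\in(0,1)$, independent of $n$, such that any two of them either coincide in $\R/\Z$ or are at distance at least $\delta/n$ there. Let $\varepsilon$ be the largest power of $\tau$ with $(1+\nu)\varepsilon<\delta/n$; it has height $O(n)$. The squares $t+[0,\varepsilon]^2$, for $t\in T$, are disjoint and contained in $[0,1]^2$. Setting $\Delta(s)=\prod_{t\in T}e_{t,\varepsilon}(s)$, we deduce from Proposition \ref{mult} and the claim that
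\begin{equation}\label{area}
\sum_{s\in S}\ell(\Delta(s))\ge n^2.
\end{equation}

Let $s\in S$ permute $P$, $P+v$ and $P+v'$, in three distinct tracks, where $P=\bigcap f_i^{-1}(I_i)$. Then $\Delta(s)$ permutes $D$, $D+\varepsilon v$ and $D+\varepsilon v'$ in the same tracks, where $D=T+\varepsilon P$. So it is conjugate to $(1\,2\,3)_D$ by an element of length $O(n)$, namely an even permutation of the tracks followed by a translation with sum zero. Moreover
$$D=\{z\in[0,1]^2:f_i(z)\in f_i(T)+\varepsilon I_i+\Z\text{ for all }i\}.$$
Indeed, the conditions for $i=1,2$ place $z$ in some square $t+[0,\varepsilon]^2$ with $t\in T$. Since $f_i([0,\varepsilon]^2)$ has length less than $\delta/n$, the $i$th condition then says exactly that $f_i(z-t)\in\varepsilon I_i$. All the endpoints involved have height $O(n)$, so by Lemma \ref{length}, $\Delta(s)$ has length $O(n)$. Hence $\ell(\Delta(s))=O(n)$, which contradicts \eqref{area} for large $n$.
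\end{proof}

\end{document}
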